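\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newtheorem{defn}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}\newcommand{\Pj}{\mathbb P}
\newcommand{\bG}{\mathbf G}\newcommand{\bJ}{\mathbf J}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Arithmeticity of Thin Groups]{Arithmeticity of Thin Groups and
Equidistribution of Totally Geodesic Subspaces}
\author{Claude}
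\date{Autonomous unpublished manuscript}

\subjclass{Primary 22E40; Secondary 30F40, 37A17, 28A78}

\begin{abstract}
We show that a Zariski dense discrete subgroup $\Gamma$ of $SO(n,1)$,
$n\geq 3$, of critical exponent greater than $1$ lies in an arithmetic
lattice of simplest type if and only if the properly immersed totally
geodesic hypersurfaces of $\Gamma\bs\Hy^n$ equidistribute. No
finiteness or topological assumption is made on $\Gamma$, and the bound
$1$ cannot be lowered. A similar criterion holds in codimension $d$ when
the exponent exceeds $d$.

We also prove that every Zariski dense subgroup of exponent greater than
$1$ in such a lattice meets infinitely many hyperplane stabilizers in
Zariski dense subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Margulis and Mohammadi \cite{MM} proved that a closed hyperbolic
$3$-manifold with infinitely many totally geodesic surfaces is
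arithmetic. Independently, Bader, Fisher, Miller and Stover \cite{BFMS}
proved this for finite volume hyperbolic manifolds of any dimension with
infinitely many maximal totally geodesic submanifolds of dimension at
least two. Both proofs begin with the fact that these submanifolds
equidistribute \cite{Rat,MoS}.

Miller \cite{Mil} has recently extended the result to convex cocompact
manifolds with Fuchsian ends: if infinitely many maximal properly
immersed totally geodesic submanifolds of dimension at least two meet
the convex core, then the manifold covers an arithmetic one. For
acylindrical $3$-manifolds, the closures of geodesic planes in the
interior of the core are known \cite{MMO2,BO}. For general manifolds of
infinite volume, such as Schottky or quasi-Fuchsian ones, we know of no
published answer to the following question.

\begin{problem}
Let $\Gamma\subset SO(n,1)$ be discrete and Zariski dense. Which
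property of the totally geodesic submanifolds of $\Gamma\bs\Hy^n$
characterises the groups $\Gamma$ that lie in an arithmetic lattice?
\end{problem}

The existence of infinitely many submanifolds through the core is not
the answer (Remark \ref{bend}). In this paper we show that
equidistribution is the answer, as soon as the critical exponent of
$\Gamma$ is larger than the codimension.

To state the result, fix $2\leq m<n$ and put $d=n-m$. Let
$G=SO(n,1)^\circ$, and let $X$ be the space of {\bf planes}, that is, of
$m$-dimensional totally geodesic subspaces of $\Hy^n$. It has a
$G$-invariant measure $dP$. For a discrete subgroup $\Gamma\subset G$,
let $\delta(\Gamma)$ be the critical exponent, $\Gamma_P$ the stabilizer
of a plane $P$, and $X_\Gamma$ the set of planes whose boundary meets
the limit set.

A {\bf periodic measure} is a $\Gamma$-invariant purely atomic Radon
measure on $X$. An orbit $\Gamma P$ carries such a measure exactly when
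it is locally finite, that is, when $\Gamma_P\bs P\to\Gamma\bs\Hy^n$ is
proper. So a periodic measure is a weighted family of properly immersed
totally geodesic submanifolds. Limits of measures are taken against
compactly supported continuous functions. We say that {\bf planes
equidistribute} in $\Gamma\bs\Hy^n$ if $dP$ is a limit of periodic
measures. Our main theorem is the following.

\begin{theorem}\label{main}
Let $\Gamma\subset G$ be discrete and Zariski dense, with
\[\delta(\Gamma)>n-m.\]
The following are equivalent.
\begin{itemize}
\item[(a)] $\Gamma$ lies in an arithmetic lattice $\Lambda\subset G$
such that $\Lambda_P\bs P$ has finite volume for some plane $P$.
\item[(b)] Planes equidistribute in $\Gamma\bs\Hy^n$.
\item[(c)] The restriction of $dP$ to $X_\Gamma$ is absolutely
continuous with respect to some limit $\lambda$ of periodic measures.
\end{itemize}
\end{theorem}

For $m=n-1$ the lattices in (a) are the arithmetic lattices of simplest
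type, which are defined by quadratic forms (see \cite{BBKS}). Hence:

\begin{corollary}\label{hyper}
A Zariski dense discrete subgroup $\Gamma\subset G$ with
$\delta(\Gamma)>1$ lies in an arithmetic lattice of simplest type if and
only if hyperplanes equidistribute in $\Gamma\bs\Hy^n$.
\end{corollary}

The group may have parabolic elements, and may be geometrically infinite
or infinitely generated. By Bowen's theorem \cite{Bow}, the corollary
applies to every non-Fuchsian quasi-Fuchsian closed surface group in
$PSL_2(\C)$. For lattices, Theorem \ref{main} and the equidistribution
result in \cite[\S3]{BFMS} give another proof of the arithmeticity
theorem of \cite{MM,BFMS}. Below the threshold, equidistribution carries
no information.

\begin{proposition}\label{below}
If $\Gamma\subset G$ is discrete and $\delta(\Gamma)<n-m$, then planes
equidistribute in $\Gamma\bs\Hy^n$. In particular, the number $1$ in
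Corollary \ref{hyper} cannot be replaced by a smaller one.
\end{proposition}

\begin{remark}\label{bend}
Bend a closed Fuchsian surface group through a small angle along a
simple closed geodesic, represented by $z\mapsto rz$ with $r>1$ (compare
\cite{MMO1}). The limit set lies in a narrow double sector about the
real axis. Every line through $0$ outside this sector bounds a plane
which crosses the convex core and is properly immersed. There are
uncountably many such planes. Yet for all but countably many bending
angles the group has a transcendental trace.
\end{remark}

\begin{remark}
We do not treat the borderline case $\delta(\Gamma)=n-m$. Also, Theorem
\ref{main} does not contain the theorem of \cite{Mil}, which for
Fuchsian ends needs only infinitely many submanifolds.
\end{remark}

An acylindrical geometrically finite cover of an arithmetic
$3$-manifold with a totally geodesic surface has infinitely many
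non-elementary properly immersed planes (see \cite[\S1]{MO2}, where this
is deduced from \cite{MMO1,MMO2,BO}). We show that an inequality on the
exponent suffices. Call a plane $P$ {\bf full} if the image of
$\Gamma_P$ in ${\rm Isom}(P)$ has Zariski closure containing
${\rm Isom}(P)^\circ$.

\begin{theorem}\label{full}
If $\Gamma$ is as in Theorem \ref{main} and satisfies its equivalent
conditions, then there are infinitely many locally finite
$\Gamma$-orbits of full planes.
\end{theorem}

For example, every Zariski dense subgroup of a Bianchi group with
exponent greater than $1$ has infinitely many inequivalent circles with
non-elementary stabilizer.

Theorem \ref{main} is deduced from a superrigidity theorem.

\begin{theorem}\label{super}
Let $\Gamma\subset G$ be finitely generated, discrete and Zariski dense,
with $\delta(\Gamma)>n-m$, and assume {\rm (c)}. Let $\ell$ be the field
generated by the matrix entries of $\Gamma$. Let $\sigma:\ell\to k$ be
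an embedding, where $k$ is $\C$ or a finite extension of $\Q_p$. If
$\sigma(\Gamma)$ is unbounded, then $k=\C$ and
\[\sigma(\tr\Ad\gamma)=\tr\Ad\gamma\qquad(\gamma\in\Gamma).\]
\end{theorem}

The proof has three steps.

(1) As in \cite{MM,BFMS}, vectors fixed by the groups $\sigma(\Gamma_P)$
yield in the limit an equivariant family of measures $\Psi(P)$ on a
projective space. This family is defined only almost everywhere.

(2) We restrict $\Psi$ to the planes through two limit points. These
points are the ends of a random geodesic built from a finite subset of
$\Gamma$. A Fourier transform computation shows that the restriction
makes sense when $\delta(\Gamma)>d$. It also shows that a function of
the plane which depends only on the two points is constant. This
replaces the unipotent dynamics of \cite{BFMS}. Marstrand's theorem was
used at the same threshold, to study unipotent flows, in
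\cite{MO1,MaS}.

(3) We show that rotating the plane about the geodesic does not change
$\Psi$, unless $\sigma$ is related to the given embedding. Over $\C$
this follows from a dimension count in the Zariski closure of
$\{(\gamma,\sigma(\gamma))\}$. Over $p$-adic fields it follows from the
connectedness of $SO(n-1)$. Here we use ideas of Bader and Furman
\cite{BF1,BF2}. The diagonal embedding of $\Gamma$ is also the main tool
in the work of Kim and Oh \cite{KO} on boundary maps which preserve
circular slices.

\section{Preliminary Results and Notation}

\subsection{Algebraic groups and measures}

Let $q=x_1^2+\cdots+x_n^2-x_{n+1}^2$ and $\bG=SO(q)$. Thus
$G=\bG(\R)^\circ$; its Lie algebra is denoted $\fg$. Points of
$\partial\Hy^n$ are null lines in $\R^{n+1}$. A plane $P$ spans a
subspace $E_P$ of signature $(m,1)$. Let
$\fh_P=\mathfrak{so}(E_P)\subset\fg$, a simple real Lie algebra, and let
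$H_P$ be the corresponding connected subgroup.

We use three known facts. In the first two, $k$ is a local field of
characteristic zero.

\smallskip
(F1) \cite[\S\S3.1, 3.2]{Zim}. Let $\mathbf L$ be a linear algebraic
$k$-group. The orbits of $\mathbf L(k)$ on the $k$-points of an
$\mathbf L$-variety are locally closed. So are its orbits on
$\Prob(\Pj(W))$, for a rational representation $W$. Hence a map from an
ergodic system to one of these spaces, whose orbit class is invariant,
takes almost all its values in one orbit. If $k=\R$, the stabilizer of
a measure on $\Pj(W)$ is a real algebraic group.

\smallskip
(F2) (Furstenberg; see \cite[\S3.2]{Zim}.) An unbounded subgroup of
$PGL(W)$ which preserves a probability measure on $\Pj(W)$ permutes a
finite non-empty set of proper non-zero subspaces. If a connected
non-compact simple Lie group acts linearly on a real space $W$, every
invariant probability measure on $\Pj(W)$ is carried by the fixed
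points.

\smallskip
(F3) (Guivarc'h--Raugi, Goldsheid--Margulis; see
\cite[Proposition 10.1]{BQ}.) Let a finite set generate a Zariski dense
subgroup of a Zariski connected semisimple real algebraic group. Let
$g_0,g_1,\dots$ be independent uniform elements of this set. The
quotient by a minimal parabolic subgroup has a unique stationary measure
$\nu$, and $g_0\cdots g_j\nu$ converges almost surely to a Dirac mass.

\subsection{A random geodesic}

From here to the end of Section \ref{padic}, $\Gamma\subset G$ is
finitely generated, discrete and Zariski dense, and $\delta(\Gamma)>d$.
Fix $o\in\Hy^n$ and write $|\gamma|={\rm dist}(o,\gamma o)$.

For a finite set $F\subset\Gamma$, give $\Omega=F^\Z$ the uniform
product measure and the shift $(T\omega)_j=\omega_{j+1}$. Write
$\omega^+=(\omega_j)_{j\geq0}$ and $\omega^-=(\omega_j)_{j<0}$. A
measure $\nu$ has {\bf finite energy} if
\[\iint|x-y|^{-d}\,d\nu(x)\,d\nu(y)<\infty.\]
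The next lemma is a variant of a construction of Bishop and Jones
\cite{BJ}.

\begin{lemma}\label{F}
There is a finite set $F$, generating $\Gamma$ as a group, such that the
limits
\[\xi_+(\omega)=\lim_j\omega_0\omega_1\cdots\omega_jo,\qquad
\xi_-(\omega)=\lim_j\omega_{-1}^{-1}\cdots\omega_{-j}^{-1}o\]
exist in $\partial\Hy^n$, and their laws $\nu_+,\nu_-$ have disjoint
supports and finite energy.
\end{lemma}

\begin{proof}
For $U,V\subset\Hy^n\cup\partial\Hy^n$ put
$\Gamma(U,V)=\{\gamma:\gamma o\in U,\ \gamma^{-1}o\in V\}$. By
compactness there are limit points $a,b$ such that the Poincar\'e series
of $\Gamma(U,V)$ has exponent $\delta(\Gamma)$ for all neighbourhoods
$U$ of $a$ and $V$ of $b$. Right multiplication by $g\in\Gamma$ replaces
$(a,b)$ by $(a,g^{-1}b)$, so we may assume $a\neq b$. Fix open
neighbourhoods $U,V$ with disjoint closures, and fix
$d<s<\delta(\Gamma)$. For arbitrarily large $R$, the set $\Gamma(U,V)$
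has at least $e^{sR}$ elements with $R\leq|\gamma|\leq R+1$. We put all
of these in $F$.

Let $S$ be a finite generating set containing $1$. Pairs of fixed points
of loxodromic elements are dense among pairs of limit points. So there
is a loxodromic $h\in\Gamma$ whose attracting and repelling points
satisfy $h^+\in U$, $h^-\in V$, and $th^+\neq h^-$ for all $t\in S$. For
large $j$ the elements $h^jth^j$, $t\in S$, lie in $\Gamma(U,V)$. Their
lengths are $2j$ times the translation length of $h$, up to a bounded
error. Choose $j$ so that these lengths are $R+O(1)$, and add the
elements to $F$. The group generated by $F$ now contains $h^jSh^{-j}$,
so it is $\Gamma$.

All constants below are independent of $R$. Put
$x_i=\omega_0\cdots\omega_{i-1}o$ and
$x_{-i}=\omega_{-1}^{-1}\cdots\omega_{-i}^{-1}o$, with $x_0=o$.
Consecutive points are at distance $R+O(1)$. The Gromov product of
$x_{i-1}$ and $x_{i+1}$ at $x_i$ is bounded, since $U$ and $V$ have
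disjoint closures. For large $R$ the sequence therefore follows a
geodesic at bounded distance. Hence $\xi_\pm$ exist. They are uniformly
separated, because the geodesic passes near $o$. As $\omega^+$ and
$\omega^-$ vary independently, the supports of $\nu_\pm$ are disjoint.

Choose $C$ with $|f|\leq R+C$ for all $f\in F$. Suppose $\xi_+(\omega)$
is within $e^{-i(R+C)}$ of a point $\zeta$. Then $x_1,\dots,x_i$ are at
bounded distance from the ray $[o,\zeta)$. Given one of these points,
the next lies in one of two balls of bounded radius. By discreteness
there are at most $C'$ choices for each letter. Thus
\[\nu_+\big(B(\zeta,e^{-i(R+C)})\big)\leq(C'e^{-sR})^i.\]
For large $R$ this gives $\nu_+(B(\zeta,r))=O(r^{s'})$ with $s'>d$,
which implies finite energy. The same argument applies to $\nu_-$.
\end{proof}

\begin{notation}
Fix $F$ as in Lemma \ref{F}. Let $Z$ be the space of pairs
$z=(\omega,e)$, where $e=(e_1,\dots,e_{n-1})$ is a positively oriented
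orthonormal basis of $(\xi_+(\omega)+\xi_-(\omega))^\perp$. It is a
principal bundle over $\Omega$ under $M=SO(n-1)$, and we give the fibres
their Haar measure. The map
\[T(\omega,e)=(T\omega,\omega_0^{-1}e)\]
preserves the resulting probability measure and commutes with $M$.

A measurable map $f$ from $\Omega$ or $Z$ to a $\Gamma$-space is
{\bf equivariant} if $f\circ T=\omega_0^{-1}f$ almost everywhere. The
maps $\xi_\pm$ are equivariant. So is the map $\pi:Z\to X$ given by
\[E_{\pi(z)}=\xi_+(\omega)+\xi_-(\omega)+\R e_1+\cdots+\R e_{m-1}.\]
Let $\kappa$ be the law of $\pi$. It is carried by $X_\Gamma$.
\end{notation}

\subsection{Planes through two limit points}

For $N>d$, let $\theta$ range over the $(N-d)$-dimensional subspaces of
$\R^N$, with the invariant measure. Let $p_\theta$ be the orthogonal
projection onto $\theta^\perp$. The following is a form of the
projection theorem of Marstrand and Mattila.

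\begin{lemma}\label{fourier}
Let $\nu$ be a compactly supported measure of finite energy on $\R^N$.
Then $p_\theta\nu$ has an $L^2$ density for almost every $\theta$. If
$\nu_1,\nu_2\leq\nu$ are non-zero measures, then $p_\theta\nu_1$ and
$p_\theta\nu_2$ are not mutually singular for a set of $\theta$ of
positive measure.
\end{lemma}

\begin{proof}
The Fourier transform of $p_\theta\nu$ is the restriction of
$\widehat\nu$ to $\theta^\perp$. Use polar coordinates and the Fourier
expression of the Riesz energy \cite[Theorem 3.10]{Mat}. For constants
$c,c'>0$ we get
\begin{align*}
\int d\theta\int_{\theta^\perp}\widehat{\nu_1}\,\overline{\widehat{\nu_2}}
&=c\int_{\R^N}\widehat{\nu_1}(x)\overline{\widehat{\nu_2}(x)}\,
\frac{dx}{|x|^{N-d}}\\
&=c'\iint\frac{d\nu_1(x)\,d\nu_2(y)}{|x-y|^d}.
\end{align*}
This holds first for $\nu_1=\nu_2$ and then by polarisation. The right
side is finite and positive. Both statements now follow from
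Plancherel's formula on $\theta^\perp$.
\end{proof}

\begin{lemma}\label{slice}
\begin{itemize}
\item[(i)] The measure $\kappa$ is absolutely continuous with respect to
$dP$.
\item[(ii)] Let $\Phi$ be a Borel map from $X$ to a standard Borel
space. If $\Phi(\pi(\omega,e))$ is almost everywhere a function of
$\omega$ alone, then it is almost everywhere constant.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $X_0\subset X$ be a Borel null set. In the Klein model, $X$ is
an open set of affine $m$-planes in $\R^n$, and $\nu_-$ is a measure on
the unit sphere. Apply Lemma \ref{fourier} with $N=n$, and Fubini's
theorem. For $\nu_-$-almost every $\eta$, the set $X_0$ meets the
manifold of planes through $\eta$ in a Lebesgue null set.

Fix such an $\eta$ in the support of $\nu_-$, and send it to infinity in
the upper half space model. Planes through $\eta$ become affine
$(m-1)$-planes in $\R^{n-1}$. The measure $\nu_+$ becomes a compactly
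supported measure of finite energy. Given $\xi_-=\eta$, the random plane
$\pi(z)$ is $\xi_++\theta$, where $\theta$ is uniform and independent of
$\xi_+$. By Lemma \ref{fourier} with $N=n-1$, it almost surely avoids
$X_0$.

(ii) Write $\Phi\circ\pi=f(\omega)$. Fix a typical $\omega^-$ and send
$\xi_-$ to infinity. For a Borel set $B$, split the space of $\omega^+$
according to whether $f\in B$ or not. This splits $\nu_+$ as
$\nu_1+\nu_2$. For almost every $\theta$, the measure $p_\theta\nu_1$ is
carried by $\{y:\Phi(y+\theta)\in B\}$, and $p_\theta\nu_2$ by the
complement. Lemma \ref{fourier} forces $\nu_1=0$ or $\nu_2=0$. Letting
$B$ run through a countable separating family, we see that $f$ does not
depend on $\omega^+$. By symmetry it does not depend on $\omega^-$.
\end{proof}

\subsection{Two lemmas on equivariant maps}

The first is the relative metric ergodicity of \cite{BF1}, in the form
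we need for a shift.

\begin{lemma}\label{isom}
Let $f$ be a measurable map from $\Omega$ to a separable metric space.
Suppose $f(T\omega)=c(\omega)f(\omega)$, where the isometry $c(\omega)$
depends only on $\omega^+$. Then $f$ depends only on $\omega^+$, almost
everywhere. The same holds with $T^{-1}$ and $\omega^-$ in place of $T$
and $\omega^+$.
\end{lemma}

\begin{proof}
Let $\omega,\omega'$ be random sequences which agree in the coordinates
$j\geq-r$ and are otherwise independent. Let $a_r$ be the mean of
$\min\{1,{\rm dist}(f(\omega),f(\omega'))\}$. The map $T^r$ carries the
coupling for $0$ to the coupling for $r$. It changes $f(\omega)$ and
$f(\omega')$ by the same isometry, so $a_r=a_0$. On the other hand
$a_r\to0$, since $f$ is a limit in measure of functions of finitely many
coordinates. Hence $a_0=0$.
\end{proof}

\begin{lemma}\label{dense}
Let $\Gamma$ be embedded as a Zariski dense subgroup of a real algebraic
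group, and let $\mathbf Y_+,\mathbf Y_-$ be homogeneous varieties of
that group. Let $b_\pm:\Omega\to\mathbf Y_\pm(\R)$ be equivariant and
depend only on $\omega^\pm$. Then no proper Zariski closed subset of
$\mathbf Y_+\times\mathbf Y_-$ contains $(b_+,b_-)$ almost surely.
\end{lemma}

\begin{proof}
Let $\mathbf Y_0$ be the smallest closed set containing $b_+$ almost
surely. We have $b_+(\omega)=\omega_0b_+(T\omega)$, and the two factors
are independent. So $f\mathbf Y_0\subset\mathbf Y_0$ for all $f\in F$,
and equality holds by Noetherianity. Thus $\mathbf Y_0$ is
$\Gamma$-invariant, and $\mathbf Y_0=\mathbf Y_+$. The same holds for
$b_-$. Since $b_+$ and $b_-$ are independent, Fubini's theorem gives the
result.
\end{proof}

\subsection{Invariant families}

\begin{defn}
Let $Y$ be a compact metrisable $\Gamma$-space. An {\bf invariant
family} on $Y$ is a Borel map $\Psi:X\to\Prob(Y)$ such that
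$\Psi(\gamma P)=\gamma\Psi(P)$ for all $\gamma\in\Gamma$ and
$\kappa$-almost every $P$. Then $\Psi\circ\pi$ is equivariant.
\end{defn}

\begin{lemma}\label{family}
Let $\lambda_i$ be periodic measures converging to $\lambda$, with
$\kappa\ll\lambda$. Let $\mathcal C\subset X\times Y$ be closed and
$\Gamma$-invariant. Suppose that for each atom $P$ of each $\lambda_i$,
the group $\Gamma_P$ fixes a point of the fibre $\mathcal C_P$. Then
there is an invariant family with $\Psi(P)$ carried by $\mathcal C_P$
for $\kappa$-almost every $P$.
\end{lemma}

\begin{proof}
Choose a fixed point for one atom in each orbit, and extend the choice
equivariantly. This lifts $\lambda_i$ to a $\Gamma$-invariant measure on
$\mathcal C$. As $Y$ is compact, a subsequence converges to a
$\Gamma$-invariant measure on $\mathcal C$ which projects to $\lambda$.
Take for $\Psi$ its disintegration over $X$.
\end{proof}

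Let $W$ be the space of traceless $q$-self-adjoint endomorphisms. It is
an absolutely irreducible representation of $\bG$, defined over $\Q$,
with finite kernel.

\begin{lemma}\label{start}
Under the hypotheses of Theorem \ref{super}, there is an invariant
family on $\Pj(W(k))$, where $\Gamma$ acts through $\sigma$.
\end{lemma}

\begin{proof}
By (c) and Lemma \ref{slice}(i), we have $\kappa\ll\lambda$. For any
plane $P$, the reflection in $E_P$ is self-adjoint, is not scalar, and
commutes with $\Gamma_P$. So $\Gamma_P$ fixes a non-zero vector of
$W(\R)$. The equations for a fixed vector are linear over $\ell$, so
they have a non-zero solution in $W(\ell)$. Apply $\sigma$, and use
Lemma \ref{family}.
\end{proof}

Note that $\sigma(\Gamma)$ and its finite index subgroups are Zariski
dense in the connected group $\bG$ over $k$. They therefore act
irreducibly on $W(k)$, and (F2) gives:
\begin{equation}\label{nomeasure}
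\text{\it if $\sigma(\Gamma)$ is unbounded, it preserves no probability
measure on $\Pj(W(k))$.}
\end{equation}

\section{Archimedean Embeddings}

\subsection{Invariance under the stabilizer of the geodesic}

\begin{notation}\label{hat}
Let $\widehat G$ be the group of real points of a connected semisimple
$\R$-group $\widehat\bG$. Suppose that $\Gamma$ is embedded in it as a
Zariski dense subgroup, and that there is an $\R$-morphism
$\widehat\bG\to\bG$ which is the identity on $\Gamma$. The basic example
is $\widehat\bG=\bG$.

The kernel of ${\rm Lie}\,\widehat G\to\fg$ has a unique complementary
ideal $\fg^\sharp\simeq\fg$. Let $G^\sharp$ be the corresponding
connected subgroup. We let $H_P^\sharp\subset G^\sharp$ be the connected
subgroup over $H_P$. We let $D(\omega)$ be the identity component of the
subgroup of $G^\sharp$ fixing $\xi_+(\omega)$ and $\xi_-(\omega)$.

A {\bf projective $\widehat G$-space} is a closed invariant subset of
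the projective space of a rational real representation. This class
contains Grassmannians, and is closed under finite products and finite
disjoint unions. It also contains the projective spaces of complex
representations, through $v\mapsto v\otimes\overline v$.
\end{notation}

\begin{proposition}\label{levi}
Let $Y$ be a projective $\widehat G$-space, and let
$\Theta:\Omega\to\Prob(Y)$ be equivariant. Then $\Theta(\omega)$ is
$D(\omega)$-invariant for almost every $\omega$.
\end{proposition}

\begin{proof}
We replace $\Theta$ by $\delta_{\xi_+}\otimes\delta_{\xi_-}\otimes
\Theta$, so that the stabilizer of $\Theta(\omega)$ fixes
$\xi_\pm(\omega)$.

Let $Q^\pm=LN^\pm$ be opposite minimal parabolic subgroups of
$\widehat G$. The group $L$ is the direct product of a compact group and
a vector group, so it has a bi-invariant metric. Apply (F3) to $F$ and
to $F^{-1}$. This gives equivariant maps
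$\beta_\pm:\Omega\to\widehat G/Q^\pm$ depending only on $\omega^\pm$.
The event that $\beta_+$ and $\beta_-$ are not opposite is
$T$-invariant. It does not have probability one, by Lemma \ref{dense},
so it is null. Thus $\beta=(\beta_+,\beta_-)$ takes values in
$\widehat G/L$.

By (F1) applied to $L$, the map $(\beta,\Theta)$ takes values in one
$\widehat G$-orbit. This orbit is $\widehat G/C$ for a real algebraic
subgroup $C\subset L$. Let
\[b_\pm:\Omega\to\widehat G/C\to\widehat G/CN^\pm\]
be the resulting equivariant maps. They lie over $\beta_\pm$.

We claim that $b_+$ depends only on $\omega^+$. Choose a Borel section
$s:\widehat G/Q^+\to\widehat G$ and put
\[f(\omega)=s(\beta_+(\omega))^{-1}b_+(\omega)\in Q^+/CN^+=L/C.\]
Then $f(T\omega)=c(\omega)f(\omega)$, where
\[c(\omega)=s(\beta_+(T\omega))^{-1}\omega_0^{-1}s(\beta_+(\omega))
\in Q^+.\]
This element depends only on $\omega^+$ and acts isometrically on $L/C$.
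The claim follows from Lemma \ref{isom}. Likewise $b_-$ depends only on
$\omega^-$.

Now $(b_+,b_-)$ lies almost surely in the image of $\widehat G/C$ in
$\widehat G/CN^+\times\widehat G/CN^-$. By Lemma \ref{dense}, this image
is Zariski dense in the product of the corresponding varieties.
Comparing dimensions,
\[\dim\widehat G-\dim C\geq2(\dim\widehat G-\dim C-\dim N^+).\]
Since $\dim\widehat G=\dim L+2\dim N^+$, this says $\dim C\geq\dim L$.
So $C$ is open in $L$.

Hence $\Theta(\omega)$ is fixed by the identity component of the
stabilizer of $\beta(\omega)$. That group contains the connected
stabilizer in $G^\sharp$ of some pair of distinct points of
$\partial\Hy^n$. It also fixes $\xi_\pm(\omega)$, so the pair is
$\{\xi_+(\omega),\xi_-(\omega)\}$.
\end{proof}

We recover the ergodicity of the frame extension. For related results
see \cite{GR,Win}.

\begin{corollary}\label{erg}
The transformation $T$ is ergodic on $Z$.
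\end{corollary}

\begin{proof}
Take an invariant set of positive measure. Its fibres over $\Omega$ have
the same positive measure, since the shift is ergodic. Let
$\Theta(\omega)$ be the normalised restriction of Haar measure to the
fibre. We view it as a measure on
$(\R^{n+1})^{n-1}\subset\Pj((\R^{n+1})^{n-1}\oplus\R)$. By Proposition
\ref{levi} with $\widehat\bG=\bG$, it is invariant under $D(\omega)$.
This group is transitive on the frames over $\omega$. So almost every
fibre has full measure.
\end{proof}

\subsection{Rigidity of invariant families}

\begin{proposition}\label{rigid}
Let $\Psi$ be an invariant family on a projective $\widehat G$-space
$Y$.
\begin{itemize}
\item[(i)] For $\kappa$-almost every $P$, the measure $\Psi(P)$ is
carried by the fixed points of $H_P^\sharp$.
\item[(ii)] If $G^\sharp$ acts trivially on $Y$, then $\Gamma$ preserves
a probability measure on $Y$.
\end{itemize}
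\end{proposition}

\begin{proof}
Embed $X$ in the Grassmannian by $P\mapsto E_P$. Apply Proposition
\ref{levi} to
\[\Theta(\omega)=\int\delta_{\pi(\omega,e)}\otimes\Psi(\pi(\omega,e))\,de.\]
Let $X(\omega)$ be the set of planes through $\xi_+(\omega)$ and
$\xi_-(\omega)$. The group $D(\omega)$ is transitive on $X(\omega)$ and
preserves the first marginal of $\Theta(\omega)$. Use the uniqueness of
disintegration, together with \cite[Appendix B]{Zim}. For almost every
$\omega$, we find that $\Psi$ agrees almost everywhere on $X(\omega)$
with a $D(\omega)$-equivariant map $X(\omega)\to\Prob(Y)$.

In case (ii), it follows that $\Psi\circ\pi$ is a function of $\omega$.
By Lemma \ref{slice}(ii) it is constant. The constant is fixed by $F$,
hence by $\Gamma$.

For (i), identify $\fg^\sharp$ with $\fg$. Let
$\mathfrak s(P)\subset\fh_P$ be the Lie algebra of the stabilizer of
$\Psi(P)$ in $H_P^\sharp$. For $P=\pi(z)$ and almost every $z$, it
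contains the stabilizer $\mathfrak z=\mathfrak{so}(m-1)\oplus\R$ of
$\xi_\pm$ in $\fh_P$. We have
\[\fh_P=\mathfrak n^-\oplus\mathfrak z\oplus\mathfrak n^+,\]
where $\mathfrak n^\pm$ are irreducible $\mathfrak z$-modules on which
$\R$ has opposite non-zero weights. So $\mathfrak s(P)$ is one of
$\mathfrak z$, $\mathfrak z+\mathfrak n^+$, $\mathfrak z+\mathfrak n^-$
and $\fh_P$.

Let $\Phi(P)$ be the set of points of $\partial P$ fixed by
$\mathfrak s(P)$. In the four cases it is $\{\xi_+,\xi_-\}$,
$\{\xi_+\}$, $\{\xi_-\}$ and $\emptyset$. By $D(\omega)$-equivariance,
the case which occurs depends only on $\omega$. Lemma \ref{slice}(ii)
shows that $\Phi\circ\pi$ is constant. The measures $\nu_\pm$ have no
atoms, so the constant is $\emptyset$. Thus $\Psi(P)$ is
$H_P^\sharp$-invariant, and (F2) applies.
\end{proof}

\subsection{Proof of Theorem \ref{super} for $k=\C$}

View $\bG(\C)$ as a real algebraic group, with Lie algebra $\fg_\C$. Let
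$\widehat\bG$ be the identity component of the real Zariski closure of
\[\{(\gamma,\sigma(\gamma)):\gamma\in\Gamma\}\subset\bG(\R)\times\bG(\C).\]
Its Lie algebra projects onto $\fg$ in the first factor, and onto a real
subalgebra $\mathfrak l\subset\fg_\C$ in the second.

The complex span of $\mathfrak l$ is normalised by $\sigma(\Gamma)$, so
it is an ideal. In the corresponding adjoint quotient, $\sigma(\Gamma)$
has finite and Zariski dense image. So the span is all of $\fg_\C$. The
radical of $\mathfrak l$ then spans a solvable ideal of $\fg_\C$, and
must vanish. Hence $\widehat\bG$ is semisimple.

Let $j:\fg\simeq\fg^\sharp\to\fg_\C$ be the second projection. Every
element $(\gamma,\sigma(\gamma))$ normalises $\fg^\sharp$. Therefore
\begin{equation}\label{inter}
j\circ\Ad\gamma=\Ad\sigma(\gamma)\circ j\qquad(\gamma\in\Gamma).
\end{equation}
The complex linear extension $j_\C:\fg_\C\to\fg_\C$ thus has an ideal as
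its image. If $j_\C$ is onto, then (\ref{inter}) gives
$\tr\Ad\gamma=\tr\Ad\sigma(\gamma)=\sigma(\tr\Ad\gamma)$, as required.

It remains to exclude the other cases. For this we replace $\Gamma$ by
the finite index subgroup which falls in $\widehat\bG$, and choose $F$
for that subgroup. The hypotheses of Theorem \ref{super} persist, and we
are in the situation of Notation \ref{hat}. Lemma \ref{start} gives an
invariant family on $Y=\Pj(W(\C))$, where $\widehat G$ acts through the
second factor.

If $j=0$, then $G^\sharp$ acts trivially on $Y$. Proposition
\ref{rigid}(ii) then contradicts (\ref{nomeasure}).

If the image of $j_\C$ is a proper non-zero ideal, then $n=3$ and $m=2$.
In this case $j$ maps $\fg$ isomorphically onto one factor of
$\fg_\C=\mathfrak{sl}_2(\C)\oplus\mathfrak{sl}_2(\C)$. We have
$W(\C)={\rm Sym}^2\C^2\otimes{\rm Sym}^2\C^2$. Under
$j(\fh_P)\simeq\mathfrak{sl}_2(\R)$, this is a sum of three copies of
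the irreducible representation of dimension three. So $H_P^\sharp$ has
no fixed point in $Y$, contrary to Proposition \ref{rigid}(i). \qed

\section{Non-Archimedean Embeddings}\label{padic}

In this section $k$ is a finite extension of $\Q_p$, and $\Gamma$ acts
on $\bG(k)$-spaces through $\sigma$.

\subsection{Invariance under rotations}

The following argument is the method of algebraic representations of
\cite{BF2}.

\begin{lemma}\label{gate}
Let $\bJ'\subset\bG$ be a $k$-subgroup. Every equivariant map
$\varphi:Z\to\bG(k)/\bJ'(k)$ is almost everywhere a function of
$\omega$ alone.
\end{lemma}

\begin{proof}
Consider the $k$-subgroups $\bJ$ for which there is an equivariant map
$f:Z\to\bG(k)/\bJ(k)$. Choose a minimal one, together with such a map
$f$.

By Corollary \ref{erg} and (F1), the pair $(f,\varphi)$ takes values in
the orbit of a single point $(\bJ(k),g\bJ'(k))$. The stabilizer of this
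point is the group of $k$-points of $\bJ\cap g\bJ'g^{-1}$. By
minimality,
\begin{equation}\label{factor}
\bJ\subset g\bJ'g^{-1},\qquad\varphi(z)=f(z)\,g\,\bJ'(k).
\end{equation}

This applies in particular to the equivariant map $z\mapsto f(zu)$, for
each $u\in M$. In that case $\bJ\subset g\bJ g^{-1}$, which forces
equality. We get
\[f(zu)=f(z)\tau(u),\qquad\tau(u)\in N_{\bG(k)}(\bJ)/\bJ(k),\]
for almost every $z$. The element $\tau(u)$ is unique. So $\tau$ is a
homomorphism, and it is measurable by Fubini's theorem. A measurable
homomorphism of second countable locally compact groups is continuous.
Now $M$ is connected and the target is totally disconnected, so $\tau$
is trivial. Hence $f$ is a function of $\omega$. By (\ref{factor}), so
is $\varphi$.
\end{proof}

\subsection{Proof of Theorem \ref{super} for $p$-adic $k$}

Suppose that $\sigma(\Gamma)$ is unbounded. Let $\Psi$ be the invariant
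family of Lemma \ref{start}. By Corollary \ref{erg} and (F1), the map
$\Psi\circ\pi$ takes values in one orbit $\bG(k)/S$ in
$\Prob(\Pj(W(k)))$.

Assume first that $S$ is compact. Then $\bG(k)/S$ has an invariant
metric, and so does $\Prob(\bG(k)/S)$ (the Prokhorov metric). Let
$f(\omega)\in\Prob(\bG(k)/S)$ be the law of $\Psi(\pi(\omega,e))$ as $e$
varies. The map $f$ is equivariant. By both parts of Lemma \ref{isom},
it depends only on $\omega^+$ and also only on $\omega^-$. So it is
constant, and its value is $\Gamma$-invariant. The barycentre of this
value is an invariant probability measure on $\Pj(W(k))$, contrary to
(\ref{nomeasure}).

Assume next that $S$ is not compact. By (F2), it permutes a finite set
of proper non-zero subspaces of $W(k)$. The stabilizer of this set is a
$k$-subgroup $\bJ'$, and it is proper because $W$ is irreducible.
Composing $\Psi$ with the projection gives a Borel map
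$\Phi:X\to\bG(k)/\bJ'(k)$ such that $\Phi\circ\pi$ is equivariant. By
Lemma \ref{gate}, $\Phi\circ\pi$ is a function of $\omega$. By Lemma
\ref{slice}(ii), it is constant. So $\sigma(\Gamma)$ lies in a conjugate
of $\bJ'$, contrary to Zariski density. \qed

\section{The Main Theorem and Its Consequences}

We now allow $\Gamma$ to be infinitely generated. The exponent of
$\Gamma$ is the supremum of those of its finitely generated subgroups
\cite{Sul}. So under the hypotheses of Theorem \ref{main}, there is a
finitely generated Zariski dense subgroup $\Gamma_0$ with
$\delta(\Gamma_0)>d$. Condition (c) passes from $\Gamma$ to its
subgroups.

\subsection{Planes with large stabilizer}

The next proposition proves Theorem \ref{full}.

\begin{proposition}\label{fullprop}
If $\Gamma$ is as in Theorem \ref{main} and satisfies {\rm (c)}, there
are infinitely many locally finite $\Gamma$-orbits of full planes.
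\end{proposition}

\begin{proof}
Construct $Z$ and $\kappa$ for $\Gamma_0$. Let $\lambda_i\to\lambda$ be
as in (c), so that $\kappa\ll\lambda$. Write
$\lambda_i=\lambda_i'+\lambda_i''$, where $\lambda_i''$ is the part
carried by full planes. After passing to a subsequence, the two parts
converge to invariant measures $\lambda'$ and $\lambda''$.

If $P$ is not full, then $\Gamma_P$ normalises a proper non-zero
subspace of $\fh_P$. Indeed, if the image of $\Gamma_P$ in
${\rm Isom}(P)$ is infinite, take the Lie algebra of its Zariski
closure. If the image is finite, take the isotropy algebra of a fixed
point. Let $Y$ be the union of the Grassmannians of $\fg$, and put
\[\mathcal C=\{(P,U)\in X\times Y:0\neq U\subsetneq\fh_P\}.\]
If $\kappa\ll\lambda'$, Lemma \ref{family} gives an invariant family
with $\Psi(P)$ carried by $\mathcal C_P$. But $\fh_P$ is simple, so
$H_P$ has no fixed point in $\mathcal C_P$. This contradicts Proposition
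\ref{rigid}(i) for $\widehat\bG=\bG$.

The density $d\lambda'/d\lambda$ is $\Gamma$-invariant. By Corollary
\ref{erg} it is $\kappa$-almost everywhere constant, and we have just
seen that the constant is not positive. Hence $\kappa\ll\lambda''$.
Since $\kappa$ has no atoms, $\lambda''$ is not carried by a countable
set. A finite union of locally finite orbits is countable and closed.
So the atoms of the measures $\lambda_i''$ fill infinitely many orbits.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Clearly (b) implies (c).

\begin{proof}[Proof that {\rm (c)} implies {\rm (a)}]
We follow Margulis's deduction of arithmeticity from superrigidity. Let
$\Gamma_1$ be any finitely generated group with
$\Gamma_0\subset\Gamma_1\subset\Gamma$. Let $\ell_1$ be its field of
matrix entries, and $K_1\subset\ell_1$ the field generated by
$\tr\Ad\Gamma_1$.

Suppose some $t=\tr\Ad\gamma$, with $\gamma\in\Gamma_1$, is not an
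algebraic integer. The field $\ell_1$ is finitely generated, and $\Q_p$
has infinite transcendence degree. So there is an embedding $\sigma$ of
$\ell_1$ in a finite extension of some $\Q_p$ with $|\sigma(t)|>1$. Then
$\sigma(\Gamma_1)$ is unbounded, contrary to Theorem \ref{super}. Thus
all these traces are algebraic integers, and $K_1$ is a number field.

Let $K\subset K_1$ be the field generated by $\tr\Ad\Gamma_0$. An
embedding $K_1\to\C$ which fixes $K$ extends to an embedding $\sigma$ of
$\ell_1$. The group $\sigma(\Gamma_1)$ is unbounded, because
$\tr\Ad\Gamma_0$ is. By Theorem \ref{super}, $\sigma$ fixes $K_1$. So
$K_1=K$. As $\Gamma_1$ was arbitrary,
$\tr\Ad\Gamma\subset\mathcal O_K$.

By Vinberg's theorem \cite{Vin}, a Zariski dense subgroup of a
semisimple group whose adjoint traces lie in $\mathcal O_K$ preserves an
$\mathcal O_K$-lattice in a $K$-form of the Lie algebra. The Zariski
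closure $\bG'$ of $\Ad\Gamma$ is then a $K$-group with
$\bG'(\R)^\circ=G$. Let $\Lambda\supset\Gamma$ be the stabilizer of this
$\mathcal O_K$-lattice in $G$.

Let $\tau:K\to\C$ be an embedding other than the inclusion. Extend it to
an embedding $\sigma$ of the field of entries of $\Gamma_0$. By Theorem
\ref{super}, $\sigma(\Gamma_0)$ is bounded. It therefore lies in a
compact form of $\bG(\C)$, on which adjoint traces are real. So $\tau$
is real. The representations $\tau\circ\Ad$ and $\Ad\circ\sigma$ of
$\Gamma_0$ are semisimple and have the same character. Hence
$\tau(\Ad\Gamma_0)$ is a bounded Zariski dense subgroup of
${\bG'}^\tau(\R)$, and this group is compact. By the theorem of Borel
and Harish-Chandra \cite{BHC}, $\Lambda$ is an arithmetic lattice.

Finally, Proposition \ref{fullprop} gives a full plane $P$. The Zariski
closure $\mathbf S$ of $\Ad\Gamma_P$ is a $K$-subgroup of $\bG'$. Its
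Lie algebra lies in $\fh_P\oplus\mathfrak{so}(d)$ and projects onto
$\fh_P$. Since $\fh_P$ is simple and non-compact, it contains $\fh_P$.
Thus $\mathbf S(\R)$ is compact modulo $H_P$, and $\mathbf S^\circ$ has
no non-trivial characters over $\R$. By \cite{BHC} again,
$\Lambda\cap\mathbf S(\R)$ is a lattice in $\mathbf S(\R)$. So
$\Lambda_P\bs P$ has finite volume.
\end{proof}

\begin{proof}[Proof that {\rm (a)} implies {\rm (b)}]
This direction is standard. A measure which is periodic for $\Lambda$ is
periodic for $\Gamma$, so we may take $\Gamma=\Lambda$. Let $P$ be as in
(a). Put $H=H_P$, and let $\widetilde H$ be the stabilizer of $P$ in
$G$. Then $\widetilde H/H$ is compact.

By Moore's ergodicity theorem, there is $g\in G$ with $\Lambda gH$ dense
in $\Lambda\bs G$. The commensurator of $\Lambda$ is dense, so it
contains a sequence $g_i\to g$. Each orbit $\Lambda g_i\widetilde H$ has
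finite volume and is closed. By Ratner's theorem \cite{Rat}, the closure
of $\Lambda g_iH$ is the support of an $H$-ergodic probability measure
$\mu_i$.

The supports of the $\mu_i$ meet a fixed compact set. By the theorem of
Mozes and Shah \cite[\S1]{MoS}, a subsequence converges to a homogeneous
probability measure $\mu$, and for large $i$ we have
${\rm supp}\,\mu_i\subset({\rm supp}\,\mu)h_i$ with $h_i\to1$. So the
support of $\mu$ contains $\Lambda g$. It is $H$-invariant, hence is all
of $\Lambda\bs G$. Thus $\mu$ is the Haar measure.

Average $\mu_i$ over $\widetilde H/H$ and lift it to $G$. The result
corresponds to a $\Lambda$-invariant Radon measure on
$X=G/\widetilde H$, carried by the countable set $\Lambda g_iP$. These
periodic measures converge to a positive multiple of $dP$.
\end{proof}

\subsection{Below the threshold}

\begin{proof}[Proof of Proposition \ref{below}]
A plane which passes near both $o$ and $\gamma o$ makes an angle
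$O(e^{-|\gamma|})$ with the direction of $\gamma o$. Averaging over
rotations about $o$, we see that for compact $C\subset X$ the set
$C\cap\gamma C$ has measure $O(e^{-d|\gamma|})$. Since
$\delta(\Gamma)<d$, the sum of these measures is finite. By the
Borel--Cantelli lemma, almost every orbit in $X$ is locally finite.
Almost every stabilizer is trivial. So $\Gamma$ has a Borel fundamental
domain $X_0$ in a conull invariant subset of $X$.

Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes on $X_0$ with
intensity $dP$, and put
\[\lambda_i=\frac1i\sum_{j\leq i}\ \sum_{P\in\Pi_j}\
\sum_{\gamma\in\Gamma}\delta_{\gamma P}.\]
The mean of each inner double sum is $dP$. Hence $\lambda_i$ is almost
surely a Radon measure, and it is periodic. The law of large numbers,
applied to a countable dense family of test functions, shows that
$\lambda_i\to dP$ almost surely.

For the last statement, take a Fuchsian Schottky group with exponent
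less than $1$ but as close to $1$ as we like. A generic small
deformation in $G$ is a Zariski dense Schottky group with a
transcendental adjoint trace. By continuity of the exponent, its
exponent is still less than $1$ and close to $1$. Hyperplanes
equidistribute for this group, and it lies in no arithmetic lattice.
\end{proof}

\end{document}
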